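# Error estimates through shocks for finite element methods without limiters, and a logarithmic bound for the Kuramoto–Sivashinsky equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider continuous interior penalty (CIP) and discontinuous Galerkin (DG) methods of any degree $p$ for Burgers' equation, without limiters. For all bounded data we prove a uniform maximum-norm bound and an error $O(h|\log h|)$ in the large scales. For CIP these bounds are uniform in the viscosity throughout the under-resolved regime. We also prove that shocks do not pollute: in smooth regions the error is $O(h^{p+1/2})$ up to a distance $O(h|\log h|)$ from a shock. The tool is a relative energy weighted by the exponential of the primitive of the error. For the Kuramoto–Sivashinsky equation with period $L$, the same tool gives $\limsup_{t\to\infty}\|u\|_\infty\le C(\log L)^{3/2}$. This proves the conjectured energy bound $L^{1/2}$ up to a logarithm; the previous bound was $L^{5/6}$.

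## 1. Introduction

Implicit large eddy simulation assumes that an energy-stable, weakly dissipative method computes the large scales accurately without resolving the small ones. Burman and Heimann [1] bound the residuals of such methods uniformly in the viscosity. To deduce an error estimate they must assume bounds on an adjoint solution that depends on the discrete solution. They note that, even for Burgers' equation, such bounds are available only for methods designed for conservation laws [1, Remark 1.1 and §2.2].

We prove unconditional error estimates for Burgers' equation, without using an adjoint.

### 1.1 The methods

Let $\bar u$ be the $L$-periodic solution (the entropy solution if $\mu=0$) of
$$\bar u_t+\bar u\bar u_x=\mu\bar u_{xx},\qquad \bar u(0)=u_0\in L^\infty .$$
Take a periodic mesh with nodes $x_i$ and cells $K$, where $h/\Lambda\le|K|\le h$, and let $p\ge1$. Derivatives are taken cellwise, and $[q]_i=q(x_i^+)-q(x_i^-)$. Let $\Pi$ be the cellwise $L^2$ projection onto $\mathbb P_p$, and $\Pi^\perp=I-\Pi$.

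Fix $\gamma_1,\gamma_2>0$, $\gamma_0\ge0$ and a positive reference speed $A_0\ge\|u_0\|_\infty$. Put
$$A=\max\{A_0,\|u_h(t)\|_\infty\},\qquad \omega_i=\gamma_1u_h(x_i)^2/A+\gamma_0A,\qquad \nu=\gamma_2/A,$$
$$B(q)=\mu\int \partial_xu_h\,q+\sum_ih^2\omega_i[\partial_xu_h]_i[q]_i+h\nu\int\Pi^\perp(u_h\partial_xu_h)\,\Pi^\perp(u_hq).$$

**CIP.** Here $V_h$ consists of the continuous periodic piecewise polynomials of degree $p$, and
$$\int(\partial_tu_h+u_h\partial_xu_h)\chi+B(\chi_x)=0\qquad\forall\chi\in V_h .$$

**DG.** Here $V_h$ is the discontinuous space, we set $\mu=0$ and $\omega_i=0$, and
$$\int\big(\partial_tu_h\,\chi-\tfrac12u_h^2\chi_x\big)-\sum_i\hat f_i[\chi]_i+B(\chi_x)=0\qquad\forall\chi\in V_h .$$
The flux $\hat f$ is that of Godunov, Engquist–Osher or local Lax–Friedrichs.

In both cases $u_h(0)=\pi_hu_0$ is the $L^2$ projection. The equations are locally Lipschitz and do not increase the $L^2$ norm, so $u_h$ exists for all time.

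For $p=1$ the last term of $B$ vanishes, and DG is the classical method. For $p\ge2$ that term is the elementwise stabilisation of [1, §5.2]. Section 8 shows that it cannot be dropped in general.

### 1.2 Results

**Theorem 1 (arbitrary data).** There are constants $C_*$ and $C$, depending only on $p,\Lambda,\gamma_0,\gamma_1,\gamma_2$, with the following property. Let $0\le\mu\le A_0h$ and $M=\max\{A_0,C_*\|u_0\|_\infty\}$. Then for all $t\ge0$:

(a) $\|u_h(t)\|_\infty\le M$.

(b) For every periodic $\chi$ of bounded variation,
$$\Big|\int_0^L(u_h-\bar u)(x,t)\,\chi(x)\,dx\Big|\le CMh\log(2+Mt/h)\,\mathrm{TV}(\chi).$$

(c) $\|u_h-\bar u\|_{L^2((0,L)\times(0,t))}\le C(MLh)^{1/2}\log(2+Mt/h)$.

If $A_0\ge C_*\|u_0\|_\infty$, then (a) gives $A\equiv A_0$, so the weights have a fixed reference speed, as in [1].

**Theorem 2 (no pollution).** Let $\mu=0$ and $T>0$. Suppose that $\bar u(\cdot,T)$ is Lipschitz on an interval $(b_-,b_+)$, whose endpoints may be shocks. Let $y_\pm$ be the limits of $x-T\bar u(x,T)$ as $x\to b_\pm$ within this interval, and suppose that $u_0$ is $C^\infty$ near $[y_-,y_+]$. Then there are $C,N_0$, independent of $h$, such that for small $h$
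$$\|(u_h-\bar u)(T)\|_{L^2(b_-+N_0h|\log h|,\ b_+-N_0h|\log h|)}\le Ch^{p+1/2}.$$

Elsewhere $u_0$ need only be bounded. Nothing is assumed about how the shocks formed or merged.

**Corollary 3.** Let $\mu=0$ and $u_0\in C^\infty$, and let $\bar u(\cdot,T)$ be Lipschitz between finitely many jumps. Then for small $h$ and every periodic Lipschitz $\chi$,
$$\|(u_h-\bar u)(T)\|_{L^1}\le Ch|\log h|,\qquad \Big|\int_0^L(u_h-\bar u)(T)\chi\Big|\le C\big(h^{p+1/2}+h^2\log^2h\big)\|\chi'\|_\infty .$$

For $p\ge2$ each Fourier mode thus converges at second order, up to logarithms, after shock formation. Second to third order is observed for CIP in [1, §6.1].

**Theorem 4 (fourth-order dissipation).**

(a) Let $L\ge2$, and let $u$ be a smooth $L$-periodic solution with mean zero of the Kuramoto–Sivashinsky equation $u_t+uu_x+u_{xx}+u_{xxxx}=0$. With a universal constant $C$,
$$\limsup_{t\to\infty}\|u(t)\|_\infty\le C(\log L)^{3/2},\qquad \limsup_{t\to\infty}\frac1{tL}\int_0^t\!\!\int_0^Lu^2\le C\log L .$$
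In particular, $\limsup_{t\to\infty}\|u(t)\|_{L^2}\le CL^{1/2}(\log L)^{3/2}$.

(b) For smooth periodic $u_0\not\equiv0$, the solution of $u_t+uu_x+\|u_0\|_\infty h^3u_{xxxx}=0$ satisfies the conclusions of Theorem 1, with $\mu=0$, $A_0=\|u_0\|_\infty$ and universal constants.

### 1.3 Previous results

*Rates through shocks.* Errors $O(h)$ and $O(h|\log h|)$ in weak norms are known for approximations with a one-sided Lipschitz bound [2, 3], including a shock-capturing finite element method [4]. No such bound is available for the oscillatory methods above. For high-order methods with shock-capturing viscosity, Cockburn and Gremaud [5] obtained the $L^1$ rates $h^{1/4}$ (DG) and $h^{1/8}$ (streamline diffusion). Accuracy away from shocks has been studied for particular difference schemes; see [6].

*Methods without shock capturing.* DG satisfies one entropy inequality [7]. Convergence without a rate, and **assuming** a uniform $L^\infty$ bound, was proved for streamline diffusion by Johnson and Szepessy [8] and for hyperviscosity by Tadmor [9]. The recent theorem of Wei and Shu [10] for damped DG methods also assumes this bound and gives no rate for discontinuous solutions. To my knowledge, neither the $L^\infty$ bound nor any rate through shocks was known for the methods of §1.1, even for $p=1$.

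*Kuramoto–Sivashinsky.* The conjectured bound is $\limsup\|u\|_{L^2}\le CL^{1/2}$. The best known bound is $CL^{5/6}$, due to Ingimarson, Kukavica and Xu [11]. Otto [12] and Goldman, Josien and Otto [13] proved polylogarithmic bounds for space-time averages of derivatives of order greater than $1/3$.

*Ideas used.* One entropy inequality selects the entropy solution of Burgers' equation [14, 15]. The proof in [15], made quantitative in [16], uses the Hamilton–Jacobi potential and a quartic div–curl expression. Both reappear in Section 2. Our weight is modelled on the Cole–Hopf transform, and the cut-off in Section 6 follows the linear theory of [17].

*Scope.* The results are one-dimensional and unforced, and time is not discretised. The Navier–Stokes question of [1] remains open, as does the Kuramoto–Sivashinsky bound without logarithms.

## 2. A weighted identity

From now on functions are defined on $\mathbb R$, and integrals without limits are over $\mathbb R$.

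Let $u$ be $C^1$ in time and smooth in $x$ between fixed nodes $x_i$. Let $U$ be a continuous primitive of $u$, and let $V$ be a comparison function, $C^1$ in time and smooth in $x$. Put
$$G=U_t+\tfrac12u^2,\qquad v=V_x,\qquad a=V_t+\tfrac12v^2,\qquad W=U-V,\qquad w=u-v .$$
For $\delta\ge1$ and a smooth function $\psi>0$, define
$$\phi=\psi e^{-W/\delta},\qquad g=\delta\psi_x/\psi,\qquad k=\delta(\psi_t+v\psi_x)/\psi,$$
$$Z=\int\phi,\qquad E=\int\phi w^2,\qquad Y=\int\phi w^4 .$$
In every use below, $\phi$ decays exponentially and the other factors are bounded.

We have $W_t+vw+\frac12w^2=G-a$. With $\mathcal F=\frac12vw^2+\frac13w^3-wG$, it follows that between nodes
$$(\tfrac12w^2)_t+\mathcal F_x=-\tfrac12v_xw^2-Gw_x-a_xw,$$
$$\delta\phi_x=(g-w)\phi,\qquad \delta(\phi_t+v\phi_x)=(k+a+\tfrac12w^2-G)\phi .$$
Multiplying the first equation by $\phi$ and integrating by parts gives
$$\begin{aligned}\frac12E'+\frac{Y}{12\delta}={}&\int\phi G\Big(\frac{w^2-2gw}{2\delta}-w_x\Big)+\sum_i\phi(x_i)[\mathcal F]_i\\&+\int\phi\Big(\frac{k+a}{2\delta}w^2+\frac{gw^3}{3\delta}-\frac{v_xw^2}2-a_xw\Big).\end{aligned}\tag{1}$$
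The coefficient $\frac1{12}=\frac13-\frac14$ comes from the nonlinearity alone. The resulting quartic term will replace the maximum principle.

If $\psi=1$ and $a=0$, we also have
$$\delta Z'=\tfrac12E-\int\phi G+\delta\int\phi v_x .\tag{2}$$

## 3. Two general estimates

Fix $x_0,t_0$, and write $z=x-x_0$ and $\tau=t_0-t$. For $\tau\ge1$ let
$$V(x,t)=-\max_{|\xi|\le2}\Big\{\xi z-\tfrac12\tau\xi^2+\sqrt{4-\xi^2}\Big\}.\tag{3}$$
The maximiser solves $z=\tau\xi+b(\xi)$, where $b(\xi)=\xi/\sqrt{4-\xi^2}$ satisfies $b'>0$ and $|b''|\le\frac32(b')^2$. Moreover $v=-\xi$ and $V_t=-\xi^2/2$. Hence $a=0$, $V(x_0,t)=-2$, and
$$|v|\le\min\{2,|z|/\tau\},\qquad|v_x|\le1/\tau,\qquad|v_{xx}|\le2/\tau,$$
$$\xi|z|-\tfrac12\tau\xi^2\le-V\le\frac{z^2}{2\tau}+2\qquad\text{for all }0\le\xi\le2.\tag{4}$$

**Property (H).** We say that $U$ has property (H) on $[0,T_*]$, with constants $C_0,\delta_0\ge1$ and $\epsilon\in[0,1]$, if $|u|\le1$ and the following holds. For $\psi=1$, every $V$ of the form (3) and every $\delta\ge\delta_0$, there is a function $D(t)\ge0$ such that, while $\tau\ge1$,
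$$\frac12E'+\frac Y{24\delta}+\frac D2\le C_0\Big(\frac1\tau+\epsilon^2\Big)E+\frac{C_0Z}{\tau^2},\qquad\Big|\int\phi G\Big|\le C_0\sqrt{DZ}+\frac E4+\frac Z\tau .$$

In this section we assume (H), and constants depend only on $C_0$ and $\delta_0$. We may suppose that $\delta_0\ge2C_0^2$.

Let $R=E/Z$. Then $R\le9$ and $Y/Z\ge R^2$. By (2),
$$-R\frac{Z'}Z\le\frac R\delta\Big(-\frac R4+C_0\sqrt{D/Z}\Big)+\frac{2R}\tau\le\frac D{2Z}+\frac{2R}\tau .$$
Since $R'=E'/Z-RZ'/Z$, Young's inequality gives
$$R'+\frac{R^2}{24\delta}+\frac D{2Z}\le C\delta\Big(\frac1\tau+\epsilon^2\Big)^2.\tag{5}$$
The right side increases with time. Comparison with the Riccati equation therefore gives, for $s<t$,
$$R(t)\le C\delta\Big(\frac1{\tau(t)}+\epsilon^2\Big)+\min\Big\{R(s),\frac{24\delta}{t-s}\Big\}.\tag{6}$$

Let $S_rF(x)=\min_y\{F(y)+(x-y)^2/2r\}$ be the Hopf–Lax semigroup. It is a contraction in $L^\infty$ and does not increase Lipschitz constants.

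**Proposition 5.** There is $C\ge1$ such that, for $0\le s\le t\le T_*$,
$$\|U(t)-S_{t-s}U(s)\|_\infty\le e(t-s),\qquad\text{where } e(r)=C\big(\log(2+r)+\epsilon^2r\big).$$

*Proof.* Take $\delta=\delta_0$ and $t_0=t+1$. For $s\le r\le t$ put
$$n(r)=(1+r-s)^{-1}+\tau(r)^{-1}+\epsilon^2 .$$
Then $|n'|\le n^2$, and $R\le Cn$ by (6). Divide (5) by $n$ and integrate by parts:
$$\int_s^t\frac D{2Zn}\le\frac{R(s)}{n(s)}+\int_s^t\frac{R|n'|}{n^2}+C\int_s^tn\le C+C\int_s^tn .$$
By (2), $|(\log Z)'|\le C(n+\sqrt{D/Z})\le C(n+D/(Zn))$. Therefore
$$|\log Z(t)-\log Z(s)|\le C\big(\log(2+t-s)+\epsilon^2(t-s)\big).\tag{7}$$

The function $W$ is $3$-Lipschitz, and (4) with $\xi=2$ gives $W(x)-W(x_0)\ge|z|-2\tau-2$. Hence
$$-\delta\log Z=\min W+O(\log(2+\tau)).$$
Again by (4), $-V\ge z^2/2\tau$ for $|z|\le\tau$, and $-V\ge|z|-\tau/2$ otherwise. Since $U$ is $1$-Lipschitz, this and the upper bound in (4) give
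$$S_\tau U(x_0)\le\min W\le S_\tau U(x_0)+2 .$$
Use these facts at the times $s$ and $t$ in (7), and note that $|S_1F-F|\le\frac12$ for $1$-Lipschitz $F$. As $x_0$ is arbitrary, the claim follows. ∎

The next result improves the assumed bound $|u|\le1$.

**Proposition 6.** For every $\eta>0$ there is $c_\eta>0$ such that
$$\sup_{x_0}\int_{x_0-1}^{x_0+1}u(x,t)^2\,dx\le\eta$$
in each of the following cases:

(i) $\epsilon=0$, $\|u(0)\|_\infty\le c_\eta$ and $t\in[0,T_*]$;

(ii) $T_*=\infty$, $U$ has period $P\ge2$, $\epsilon>0$, $\epsilon\log(P/\epsilon)\le c_\eta$, and $t$ is sufficiently large.

*Proof.* Let $T\ge3$ be a large constant and $c_\eta=T^{-1/2}$. In both cases $\epsilon^2T\le3$.

*Step 1: the slope of $U$ is small at large scales.* Write $F\in\mathcal L(\lambda,d)$ if $|F(x)-F(y)|\le\lambda|x-y|+d$ for all $x,y$. For Lipschitz $F$ in this class, $S_rF$ has Lipschitz constant at most $\lambda+\sqrt{2d/r}$. Indeed, its derivative is $(x-y)/r$ almost everywhere, where $y$ is a minimiser. If $|x-y|=r\xi$ with $\xi>\lambda$, compare $y$ with the point between $x$ and $y$ at distance $r\lambda$ from $x$. This gives $r(\xi-\lambda)^2\le2d$.

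Put $t_j=t-(2^j-1)T$. By Proposition 5, if $U(t_{j+1})\in\mathcal L(\lambda_{j+1},2e(2^{j+1}T))$, then
$$U(t_j)\in\mathcal L(\lambda_j,2e(2^jT)),\qquad\lambda_j=\lambda_{j+1}+\Big(\frac{4e(2^{j+1}T)}{2^jT}\Big)^{1/2}.$$
We start this downward induction at an index $J$, with $\lambda_J=T^{-1/2}$.

- In case (i), let $J$ be the largest index with $t_J\ge0$. Then $t_J<2^JT$, and we apply Proposition 5 on $[0,t_J]$.
- In case (ii), let $J=\lceil\log_2(P/\epsilon^2)\rceil$ and take $t$ so large that $t_J\ge0$. Then $\operatorname{osc}U(t_J)\le P\le2e(2^JT)$.

In both cases $\epsilon J\le CT^{-1/2}$. Summing gives $\lambda_0\le C(\log T/T)^{1/2}$. With $\delta=\delta_0\log T$, we conclude that
$$U(t)\in\mathcal L\big(C_1\sqrt{\delta/T},\,C_1\delta\big),\tag{8}$$
where $C_1\ge1$ is independent of $T$.

*Step 2: the local energy is small.* Use this $\delta$, and choose the time origin in (3) so that $\tau(t)=T$. Put $\ell=\sqrt{\delta T}$. Apply (8), and (4) with $\xi=(C_1+1)\sqrt{\delta/T}$, which is at most $2$ for large $T$. At time $t$ we obtain
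$$\phi(x)\le C\phi(x_0)e^{-|z|/\ell}.\tag{9}$$

We claim that $R(t)\le C\delta/T$. For $t\ge T$ this follows from (6). For $t<T$ we are in case (i), and $T\le\tau(0)\le2T$. At time $0$, (9) then holds as well, $\phi\ge c\phi(x_0)$ for $|z|\le\ell$, and $|w|\le T^{-1/2}+|z|/T$. Thus $R(0)\le C\delta/T$, and (6) again proves the claim.

For $|z|\le1$ we have $\phi\ge e^{-3}\phi(x_0)$ and $|v|\le1/T$. By (9),
$$\int_{|z|\le1}u^2\le\frac{CRZ}{\phi(x_0)}+\frac C{T^2}\le\frac{C\delta\ell}T\le\frac{C(\log T)^{3/2}}{T^{1/2}} .$$
Choose $T$ so large that this is at most $\eta$. ∎

## 4. The finite element methods have property (H)

Let $M\ge A_0$, and consider a time interval on which $\|u_h\|_\infty\le M$. We pass to *mesh units*, dividing lengths by $h$, speeds by $M$ and times by $h/M$. We write $u$ for the rescaled $u_h$. Then
$$|u|\le1,\qquad\mu\le1,\qquad\nu\ge c,\qquad\nu\|u\|_\infty^2\le C,\qquad cu(x_i)^2\le\omega_i\le C\ \ \text{(CIP)}.$$
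For DG, each of the three fluxes satisfies
$$0\le(\tfrac12s^2-\hat f_i)\operatorname{sgn}[u]_i\le2|[u]_i|\qquad\text{for }s\text{ between }u(x_i^-)\text{ and }u(x_i^+).\tag{10}$$
Constants in this section depend only on $p$, $\Lambda$ and the $\gamma_j$. In particular, they do not depend on $M/A_0$. We write $\|\cdot\|_K$ for the $L^2(K)$ norm.

### 4.1 The defect $G$

The mean of $u$ is conserved, so $G$ is periodic. Choose the time-dependent constant in $U$ so that $G$ has mean zero. We claim that
$$\int Gq=B(q)\qquad\text{for every }q\in\mathbb P_{p-1}(K)\text{ extended by zero,}\tag{11}$$
and hence for every exponentially decaying cellwise polynomial $q$ of degree $p-1$.

For CIP, the scheme gives the periodic version of (11) when $q$ has mean zero. For $q=1$ both sides vanish.

For DG, testing with indicators of cells shows that $U_t(x_i)+\hat f_i$ has a value $c(t)$ independent of $i$. The scheme then reads $\int(G-c(t))q=B(q)$. Taking $q=1$ over a period gives $c(t)=0$. This proves (11), and also
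$$G(x_i^\pm)=\tfrac12u(x_i^\pm)^2-\hat f_i\qquad\text{(DG)}.\tag{12}$$

Define the nonnegative local dissipations
$$d_K=\mu\|u_x\|_K^2+\nu\|\Pi^\perp(uu_x)\|_K^2,\qquad d_i=\begin{cases}\omega_i[u_x]_i^2&\text{(CIP)},\\[2pt] \int_{u(x_i^-)}^{u(x_i^+)}(\frac12s^2-\hat f_i)\,ds&\text{(DG)}.\end{cases}$$
Let $\phi_K$ be the value of $\phi$ at the midpoint of $K$, and set
$$D=\sum_K\phi_Kd_K+\sum_i\phi(x_i)d_i .$$

For CIP, $[\mathcal F]_i=0$. For DG, use (12) to regard $\mathcal F$ as a function of the trace of $u$. Its derivative is $vw+w^2-wu-G=-G$, so $[\mathcal F]_i=-d_i$.

**Lemma 7.** There is $\eta_0>0$ such that $|\phi_x|\le\eta_0\phi$ implies $\int\phi G^2\le CD$.

*Proof.* Let $\hat d_K$ be the sum of the dissipations of $K$, its endpoints and its two neighbouring cells. For $q\in\mathbb P_{p-1}(K)$ extended by zero, $|B(q)|\le C\hat d_K^{1/2}\|q\|_K$. Since $G_x=u_t+uu_x$, we also have $\|\Pi^\perp G_x\|_K^2\le Cd_K$.

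*DG.* The integrand in $d_i$ is $1$-Lipschitz, so (10) and (12) give $G(x_i^\pm)^2\le Cd_i$. The polynomial $G|_K\in\mathbb P_{2p}$ is determined by $\Pi^\perp G_x$, its moments against $\mathbb P_{p-1}$ and its two endpoint values. Indeed, if all these vanish, then $G$ is a combination of the Legendre polynomials of degrees $p$ and $p+1$ that vanishes at both ends, so $G=0$. Equivalence of norms and (11) give $\|G\|_K^2\le C\hat d_K$.

*CIP.* Here $[G_x]_i^2=u(x_i)^2[u_x]_i^2\le Cd_i$. Averaging the values of $\Pi G_x$ at the nodes gives $\zeta\in V_h$ with $\|G_x-\zeta\|_K^2\le C\hat d_K$. Let $\chi$ be the continuous Lagrange interpolant of $\phi\zeta$ of degree $p$. Interpolation reproduces $\phi_K\zeta$, so $\|\chi-\phi\zeta\|_K\le C\eta_0\phi_K\|\zeta\|_K$. By (11),
$$\int\phi\zeta^2=\int(\phi\zeta-\chi)\zeta+\int\chi(\zeta-G_x)-B(\chi_x)\le C\eta_0\int\phi\zeta^2+C\Big(D\int\phi\zeta^2\Big)^{1/2}.$$
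For small $\eta_0$ this yields $\int\phi G_x^2\le CD$. Also $|\int_KG|\le C\hat d_K^{1/2}$ by (11). Poincaré's inequality on each cell completes the proof. ∎

### 4.2 The weighted energy estimate

Let $\tilde v$ be the continuous Lagrange interpolant of $v$ of degree $p$. Define the cellwise constant consistency error $\theta$ by
$$\theta_K=\|v-\tilde v\|_{W^{1,\infty}(K)}+\mu^{1/2}\|\tilde v_x\|_K+\nu^{1/2}\|\Pi^\perp(u\tilde v_x)\|_K .$$
It satisfies $\theta_K\le C\|v_x\|_{L^\infty(K)}$.

**Lemma 8.** Suppose that $|v|\le2$, $|v_x|\le1$ and $|g|\le\bar g\le1$, where $|\bar g_x|\le\bar g$. There is $\delta_0$ such that, for all $\delta\ge\delta_0$, Lemma 7 applies and
$$\frac12E'+\frac Y{24\delta}+\frac D2\le\int\phi\Big(\frac{k+a+C\bar g^2}{2\delta}w^2+\frac{|v_x|}2w^2+|a_xw|+C\theta^2\Big).$$

*Proof.* Lemma 7 applies for large $\delta$, because $|\phi_x|\le4\phi/\delta$. Put
$$\tilde w=u-\tilde v,\qquad m_K=\|w\|_K+\theta_K,\qquad\bar g_K=\max_K\bar g,\qquad r_K=\theta_K+m_K(m_K+\bar g_K)/\delta .$$
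By inverse inequalities, on $K$ we have
$$|w|+|\tilde w_x|\le Cm_K,\qquad|\phi-\phi_K|\le C\phi_K(m_K+\bar g_K)/\delta .$$
Let $q=\phi_K\tilde w_x$ on each $K$, and $Q=\sum_K\phi_Kr_K^2$. Then $|\phi w_x-q|\le C\phi_Kr_K$ on $K$. By (11) and Lemma 7, the first integral on the right of (1) is at most $-B(q)+C\sqrt{DQ}$.

The cell terms of $B(q)$ are at least $\phi_K(d_K-d_K^{1/2}\theta_K)$. Since $v_x$ is continuous,
$$[q]_i=\phi(x_i)[u_x]_i+O\Big(\sum_{K:\,x_i\in\partial K}\phi_Kr_K\Big).$$
Thus the node dissipation comes from $B(q)$ for CIP and from $[\mathcal F]_i$ for DG. In both cases the first line on the right of (1) is at most
$$-D+C\sqrt{DQ}\le-\tfrac12D+CQ .$$
Since $\theta\le C$ and $\bar g$ varies by a bounded factor on each cell,
$$Q\le C\int\phi\big(\theta^2+\delta^{-2}(w^4+\bar g^2w^2)\big).$$
Finally, $\frac13|gw^3|\le\frac1{48}w^4+\frac43\bar g^2w^2$. Choose $\delta_0$ so large that $C\delta^{-2}\le1/(48\delta)$. ∎

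For $V$ as in (3) and $\psi=1$, we have $a=k=\bar g=0$ and $\theta\le C/\tau$. Lemmas 7 and 8 therefore give (H) with $\epsilon=0$.

## 5. Proof of Theorem 1

We use the classical bound for the $L^2$ projection on quasi-uniform meshes [18], which is trivial for DG. In the original units it reads
$$|\pi_hF(x)|\le Ch^{-1}\int e^{-c|x-y|/h}|F(y)|\,dy.\tag{13}$$

**(a)** In mesh units, (13) gives $\|u(0)\|_\infty\le C/C_*$. Property (H) holds on the maximal time interval on which $|u|\le1$. If $C_*$ is large, Proposition 6(i) and the inverse inequality give $|u|\le\frac12$ on that interval. By continuity the interval is $[0,\infty)$.

**(b)** Let $\bar U$ be the primitive of $\bar u$ with $\bar U_t+\frac12\bar u^2=\mu\bar u_x$ and $\bar U(0,0)=U(0,0)$. The indicator of an interval agrees, outside two cells, with an element of $V_h$ bounded by $1$. Orthogonality of $\pi_h$ therefore gives $\|U(0)-\bar U(0)\|_\infty\le C$ in mesh units.

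If $\mu=0$, then $\bar U(t)=S_t\bar U(0)$. If $0<\mu\le1$, then $\bar U$ itself has property (H), with $G=\mu\bar u_x$ and $D=\mu\int\phi\bar u_x^2$. Indeed, $\int\phi G^2\le D$, and the first term on the right of (1) is
$$-D+\int\phi G\Big(\frac{w^2}{2\delta}+v_x\Big)\le-\frac D2+\frac{CY}{\delta^2}+\frac{CZ}{\tau^2}.$$
So Proposition 5 applies to $\bar U$ on $[s,t]$ for $s>0$, and we let $s\to0$.

Now apply Proposition 5 to $U$ and use that $S_t$ is a contraction. Writing $U_h$ for $U$ in the original units, we get
$$\|U_h(t)-\bar U(t)\|_\infty\le\mathcal E(t):=CMh\log(2+Mt/h).\tag{14}$$
Integration by parts gives (b).

**(c)** Times below $h/M$ contribute at most $4MLh$ to the squared norm. For later times write $(u_h-\bar u)^2=u_h^2-\bar u^2-2\bar u(u_h-\bar u)$. Since $G$ has mean zero,
$$\int_0^L(u_h^2-\bar u^2)=-2\frac d{dt}\int_0^L(U_h-\bar U).$$
Oleinik's inequality $\bar u_x(\cdot,s)\le1/s$ gives $\mathrm{TV}(\bar u(s))\le2L/s$. Hence, by (14),
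$$\int_{h/M}^t\int_0^L(u_h-\bar u)^2\le4L\,\mathcal E(t)\big(1+\log(Mt/h)\big).$$
This proves (c). ∎

## 6. Proof of Theorem 2 and Corollary 3

In this section constants may depend on the data, but not on $h$.

**Step 1: a smooth region with outflow sides.** Let $U_0'=u_0$ and $X(y,t)=y+tu_0(y)$. For $x\in(b_-,b_+)$, the point $y=x-T\bar u(x,T)$ is the Hopf–Lax minimiser. It is nondecreasing and Lipschitz in $x$, and $X(y,T)=x$. Hence $X_y(\cdot,T)\ge c$ on $[y_-,y_+]$. As $X_y$ is affine in $t$, we have $X_y\ge c$ for $y$ near this interval and $0\le t\le T$.

Such a point $y$ is a minimiser for $(X(y,t),t)$ if and only if $1+t\,m(y)\ge0$, where
$$m(y)=\inf_{s\ne0}2s^{-2}\big(U_0(y+s)-U_0(y)-su_0(y)\big).$$
The $y$-derivative of the expression in the infimum is $2s^{-2}(u_0(y+s)-u_0(y)-su_0'(y))$, which is bounded uniformly in $s$. So $m$ is Lipschitz near $[y_-,y_+]$, and $m\ge-1/T$ on that interval.

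Take $\sigma>0$ small, and let $y_--\sigma(T-t)\le y\le y_++\sigma(T-t)$. Then
$$1+t\,m(y)\ge(T-t)\big(T^{-1}-\sigma T\operatorname{Lip}m\big)\ge0 .$$
Consequently $\bar u(X(y,t),t)=u_0(y)$. Thus $\bar u$ is smooth, with bounded derivatives, on the intervals
$$\Omega_t=(\beta_-(t),\beta_+(t)),\qquad\beta_\pm(t)=X\big(y_\pm\pm\sigma(T-t),t\big).$$
We have $\beta_\pm(T)=b_\pm$, and $\pm(\bar u-\beta_\pm')=\sigma X_y\ge c$ on the two sides.

**Step 2: the comparison function.** Pass to mesh units, keeping the letter $h$ for the original mesh size. The final time and $|\Omega_t|$ are now of order $1/h$. On $\Omega_t$ we have $|\partial_x^j\bar u|\le C_jh^j$. Also $\nu\le\gamma_2M/A_0\le C$.

Choose $\rho\in C_c^\infty$ such that convolution with $\rho$ reproduces $\mathbb P_{p+1}$, with $\|\rho\|_{L^1}\le2$ and $\|\rho'\|_{L^1}\le1$. (Correct the moments of a positive kernel by widely dilated bumps, and then dilate the result.) Let $V=\rho*\bar U$, so that $a=\frac12(v^2-\rho*\bar u^2)$. Everywhere,
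$$|v|\le2,\qquad|v_x|\le1,\qquad|a|+|a_x|+\theta\le C,\qquad|W|\le C_2|\log h|,$$
where the last bound is (14). Moreover $|W(\cdot,0)|\le C$.

Let $\Omega_t'$ be $\Omega_t$ with a sufficiently large fixed length removed at each end. On $\Omega_t'$,
$$|V-\bar U|+|v-\bar u|\le Ch^{p+1},\qquad|v_x|\le Ch,\qquad|a|+|a_x|\le Ch^{p+2},$$
$$\theta_K\le C(h^{p+1}+h\|w\|_K).$$
For the last bound, write $u\tilde v_x=vv_x+wv_x+u(\tilde v-v)_x$.

**Step 3: the cut-off.** Take $\delta=\delta_0$, $N=C_2+2p+1$ and a small $\kappa\in(0,1]$. Set
$$\psi=(1+e^{z_-}+e^{z_+})^{-1},\qquad z_\pm=\pm\frac\kappa\delta\big(x-\beta_\pm(t)\big)+N|\log h| .$$
Then $g=\kappa\psi(e^{z_-}-e^{z_+})$, and Lemma 8 applies with $\bar g=\kappa(1-\psi)$. Furthermore,
$$k+C\bar g^2\le\kappa\psi\sum_\pm e^{z_\pm}\big(C\kappa\mp(v-\beta'_\pm)\big).$$
Consider one term of this sum at a point of $\Omega_t'$. Within distance $c/h$ of $\beta_\pm$ it is nonpositive, by Step 1, if $c$ and $\kappa$ are small. Farther away, $e^{z_\pm}\le h$ for small $h$. Thus $k+C\bar g^2\le Ch$ on $\Omega_t'$.

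The integral of $\phi$ outside $\Omega_t'$ is at most $Ch^{N-C_2}=Ch^{2p+1}$. Lemma 8 now gives
$$E'+D\le ChE+Ch^{2p+2}\int_{\Omega_t}\phi+Ch^{2p+1}.\tag{15}$$
Apply (13) to $u_0-\chi$, where $\chi\in V_h$ is bounded and interpolates $u_0$ in the smooth neighbourhood. This gives $|w(\cdot,0)|\le Ch^{p+1}$ on $\Omega_0'$, and so $E(0)\le Ch^{2p+1}$.

**Step 4: removing the weight.** Let $x_c(t)$ be the midpoint of $\Omega_t$, and $W_*=W(x_c(0),0)$. We work on the maximal initial time interval on which $|W(x_c(t),t)-W_*|\le1$.

We have $2\delta\,\partial_x\sqrt\phi=(g-w)\sqrt\phi$, and $g$ has the sign of $x_c-x$. Integrating from $x_c$ gives $\sqrt\phi\le C+Ch^{-1/2}E^{1/2}$ on $\Omega_t$. Hence
$$h^{2p+2}\int_{\Omega_t}\phi\le Ch^{2p+1}+Ch^{2p}E .$$
By (15) and Gronwall's lemma,
$$E(t)+\int_0^tD\le Ch^{2p}.\tag{16}$$

Let $I_t=\{z_-\le0,\ z_+\le0\}$. On this interval $\psi\ge\frac13$, so the oscillation of $e^{-W/2\delta}$ is at most $Ch^{-1/2}E^{1/2}\le Ch^{p-1/2}$. For small $h$ it follows that $c\le\phi\le C$ on $I_t$, and that
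$$\|w\|^2_{L^2(I_t)}\le Ch^{2p},\qquad\operatorname{osc}_{I_t}W\le Ch^{p-1/2}.\tag{17}$$

Let $\overline W(t)$ be the mean of $W$ over $\{|x-x_c(t)|\le c/h\}\subset I_t$. Recall that $W_t=G-a-vw-\frac12w^2$ and $|x_c'|\le C$. By Lemma 7,
$$|\overline W'|\le Ch^{1/2}(D^{1/2}+E^{1/2})+Ch^{p+2}.$$
Integrate over a time of order $1/h$ and use (16) and (17):
$$|W-W_*|\le Ch^{p-1/2}\quad\text{on }I_t.\tag{18}$$
For small $h$ this improves the assumed bound, so (17) and (18) hold up to the final time.

The interval $I_t$ omits a length $N\delta|\log h|/\kappa$ at each end of $\Omega_t$. Returning to the original units in (17) proves Theorem 2. ∎

**Proof of Corollary 3.** Apply Theorem 2 between consecutive jumps. The omitted set has measure $O(h|\log h|)$, and $u_h$ is bounded there by Theorem 1(a). This gives the $L^1$ estimate.

For smooth $u_0$ we have $U_h(0)-\bar U(0)=O(h^{p+1})$. By (18), $|U_h-\bar U|(T)\le Ch^{p+1/2}$ outside the omitted set. Inside it we use (14). Thus
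$$\|(U_h-\bar U)(T)\|_{L^1}\le C(h^{p+1/2}+h^2\log^2h),$$
and integration by parts finishes the proof. ∎

## 7. Proof of Theorem 4

**Lemma 9.** Let $0\le\epsilon\le1$, and let $u$ be a smooth periodic solution of
$$u_t+uu_x+\epsilon u_{xx}+u_{xxxx}=0\tag{19}$$
with $|u|\le1$. The primitive $U$ for which $G=-\epsilon u_x-u_{xxx}$ has property (H), with this $\epsilon$ and universal constants $C_0,\delta_0$.

*Proof.* Let $D=\int\phi u_{xx}^2$. Then $\int\phi w_{xx}^2\le2D+CZ/\tau^2$. We use $\delta\phi_x=-w\phi$ and $|w|\le3$ throughout. Integration by parts gives
$$\int\phi w_x^2=-\int\phi ww_{xx}+\frac Y{3\delta^2},$$
$$\int\phi w^2w_x^2=-\frac13\int\phi w^3w_{xx}+\frac1{15\delta^2}\int\phi w^6\le C\Big(Y+D+\frac Z{\tau^2}\Big).$$
The part $-u_{xxx}$ of $G$ contributes to (1) the amount
$$\begin{aligned}\int u_{xx}\,\partial_x\Big[\phi\Big(\frac{w^2}{2\delta}-w_x\Big)\Big]&=-D+\int\phi u_{xx}\Big(v_{xx}+\frac{2ww_x}\delta-\frac{w^3}{2\delta^2}\Big)\\&\le-\frac34D+\frac C{\delta^2}(Y+D)+\frac{CZ}{\tau^2}.\end{aligned}$$
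The part $-\epsilon u_x$ contributes
$$\begin{aligned}\epsilon\int\phi(w_x+v_x)\Big(w_x-\frac{w^2}{2\delta}\Big)&\le2\epsilon\int\phi w_x^2+\frac Z{\tau^2}+\frac Y{\delta^2}\\&\le\frac D8+C\epsilon^2E+\frac{CY}{\delta^2}+\frac{CZ}{\tau^2}.\end{aligned}$$
For large $\delta$ these bounds give the first inequality of (H). The second follows from
$$\int\phi G=-\frac1\delta\int\phi wu_{xx}-\frac\epsilon\delta E-\epsilon\int\phi v_x .$$
This proves the lemma. ∎

We also need two standard consequences of Duhamel's formula and the bounds $\|\partial_x^je^{-t\partial_x^4}\|_{L^\infty\to L^\infty}\le Ct^{-j/4}$, $j\le3$. A solution of (19) with $|u|\le1$ satisfies
$$\|u(t)\|_\infty\le C\|u(0)\|_\infty\quad(t\le1),\qquad\|u_x(t)\|_\infty\le C\quad(t\ge1).\tag{20}$$
By the second bound we can fix a universal $\eta>0$ such that, for $t\ge1$, the conclusion of Proposition 6 implies $\|u(t)\|_\infty\le\frac14$.

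**(a)** Let $M=2\limsup_{t\to\infty}\|u(t)\|_\infty$. This is finite, because $\|u(t)\|_{L^2}$ is bounded in time (see [11]) and the equation is smoothing. We may assume that $M\ge1$ and, after shifting time, that $|u|\le M$.

Write $u(x,t)=M\tilde u(M^{1/3}x,M^{4/3}t)$. Then $\tilde u$ solves (19) with $\epsilon=M^{-2/3}$. It has mean zero, so its primitive has period $P=LM^{1/3}$.

If $\epsilon\log(P/\epsilon)\le c_\eta$, Proposition 6(ii) gives $\limsup\|\tilde u\|_\infty\le\frac14$. But this upper limit equals $\frac12$. Therefore
$$c_\eta M^{2/3}<\log(LM),$$
which implies $M\le C(\log L)^{3/2}$.

For the time average, rescale instead with $M=C(\log L)^{3/2}$, where $C$ is large enough that $M\ge1$ and eventually $|u|\le M$. The primitive $U(0)$ is bounded, so Proposition 5 gives $\limsup\|U(t)\|_\infty/t\le C\epsilon^2$. The spatial mean of $U_t$ is $-\frac12$ times that of $\tilde u^2$. The long-time mean of $u^2$ is therefore at most $CM^2\epsilon^2=CM^{2/3}\le C\log L$.

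**(b)** Divide speeds by $M=C_*\|u_0\|_\infty$ and lengths by $hC_*^{-1/3}$. This gives (19) with $\epsilon=0$ and $\|u(0)\|_\infty=1/C_*$. Now repeat Section 5, with Lemma 9 in place of Section 4 and (20) in place of the inverse inequality. ∎

## 8. Sharpness

**The rates.** Suppose that $\bar u$ has a jump in the middle of a cell. By scaling, every element of $V_h$ has an error of at least $ch^{1/2}$ in $L^2$ and $ch$ in $L^1$. Testing with a function $\chi$ supported in that cell and orthogonal to $\mathbb P_p$ gives errors of at least $ch\,\mathrm{TV}(\chi)$ and $ch^2\|\chi'\|_\infty$. Hence Theorem 1(b), Theorem 1(c) and the first bound of Corollary 3 are optimal up to logarithms. So is the second bound of Corollary 3 when $p\ge2$.

**The elementwise term.** Consider DG with $p=2$ and $\gamma_2=0$ on a uniform mesh with an even number of cells. Let $\xi\in[-1,1]$ be the local coordinate of a cell. Take $u_0=3-5\xi^2$ on each cell in $(0,L/2)$, and $u_0=-2$ elsewhere.

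This function is continuous, every flux equals $2$, and $u_0^2-4$ is orthogonal to $\mathbb P_1$ on each cell. It is therefore a steady state of the scheme. As $h\to0$, however, the exact solutions converge weakly to the entropy solution with initial values $\frac43$ and $-2$ on the two halves, which is not steady. So Theorem 1(b) fails without the elementwise term.
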